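# Scaling limit of self-repelling walks with a finite-range positive definite interaction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study nearest-neighbor walks on $\mathbb Z$ that are pushed by a linear combination of the gradients of their own edge local time. Erschler, Tóth and Werner found a stationary Gibbs measure for these walks when the interaction kernel is positive definite, and asked whether the scaling limit of the solvable bond-repulsion model persists. We prove that it does for every symmetric kernel of finite range with a strictly positive Fourier transform, whatever its range, its signs and its strength. Started from zero local time, the walk is recurrent and converges, under the $n^{2/3}$ scaling, to the true self-repelling motion.

## 1. Introduction

The "true" self-avoiding walk was proposed by Amit, Parisi and Peliti (1983) as a model of a growing polymer. The walker records how often it has visited each place and prefers the less visited direction. In dimension one, its displacement after $n$ steps is expected to be of order $n^{2/3}$.

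This exponent was established by Tóth (1995) for a version in which the walker only compares the two edges adjacent to its position. The limit, called the true self-repelling motion, was constructed by Tóth and Werner (1998). Convergence of the paths was proved by Kosygina and Peterson (2025).

The limit is sensitive to the rule. Attraction by the next edges may confine the walk to finitely many sites [Erschler, Tóth and Werner (2012b), Kious (2016)]. Erschler, Tóth and Werner (2012a) therefore asked which local rules lead to the true self-repelling motion, and singled out positive definiteness as the relevant condition. Our aim is to prove that strict positive definiteness is sufficient.

### 1.1. The model

Edges are identified with half-integers. For a nearest-neighbor path $(X_n)$ started from $0$, let $L_n(z)$ be the number of crossings of the edge $z$ in the first $n$ steps. Given an even function $V:\mathbb Z\to\mathbb R$ supported in $[-R,R]$, with $R\ge1$, set
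$$\eta_n(x)=L_n(x+\tfrac12)-L_n(x-\tfrac12),\qquad \Delta_n=(V\eta_n)(X_n),$$
where $V\eta$ denotes the convolution. The walk is defined by
$$\mathbb P(X_{n+1}=X_n\pm1\mid X_0,\dots,X_n)=\frac{e^{\mp\Delta_n}}{2\cosh\Delta_n}.\tag{1.1}$$
Our only assumption is
$$\widehat V(\vartheta)=\sum_xV(x)e^{ix\vartheta}>0\qquad\text{for all real }\vartheta.\tag{1.2}$$
Tóth's model is the case where $V$ is supported at the origin.

### 1.2. Ray–Knight viewpoint and loss of the Markov property

In Tóth's model, the sequences of decisions taken at different sites are independent. The local time profile at an inverse local time is then a Markov chain in the space variable. The same structure underlies the continuous-time model of Tóth and Vető (2011). It also underlies the examples of Kosygina, Marêché, Mountford and Peterson (2026), who show how to deduce the convergence of a walk from that of its profiles.

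For general $V$, this independence is lost. Erschler, Tóth and Werner (2012a) showed that the gradient seen from the walker still has a stationary Gibbs measure, as does the environment of the Brownian polymer [Tarrès, Tóth and Valkó (2012)]. This says little about the walk started from zero local time. The first passages leave an asymmetric trail, and a residual slope of order $1/h$ at height $h$ would be enough to alter the limit or to destroy recurrence. To our knowledge, even recurrence has not been established in the literature under (1.2).

### 1.3. Present contribution

We prove recurrence and the functional limit theorem under (1.2); see Theorem 2.4. The proof has three stages.

The first is an a priori Gaussian bound on the gradient. There is no maximum principle in general, so we use a weighted energy and a pathwise coercivity inequality.

The second is a local equilibrium theorem: wherever the profile is high, its next increment has the Gibbs conditional law, up to a superpolynomially small error. We balance the dissipation of entropy against its flux through a boundary, as in Holley and Stroock (1977); see Marcovici and Taati (2026) for a related use of entropy. Here each site is observed at its own clock, and the entropy is conditional on a whole half-line. The estimate is closed by the hole-filling device of Widman (1971), in the plane of positions and local times.

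The third stage treats the places where the profile is low, rules out abnormally fast crossings, and identifies the limit. As in Kosygina and Peterson (2025), the path is recovered from the profiles and their merging points.

### 1.4. Prospects

We do not treat kernels for which $\widehat V$ has zeros. These include the original discrete-time walk with site repulsion. Nor do we treat the Brownian polymer of Durrett and Rogers (1992). In both cases some modes relax arbitrarily slowly, and our entropy estimate does not close.

The results are stated in Section 2. Section 3 describes the Gibbs structure and Section 4 gives the a priori bound. Local equilibrium is proved in Section 5. Section 6 contains the long-time estimates, and Section 7 completes the proof.

## 2. Main results

### 2.1. Set-up

Let $U(\eta)=\frac12\langle\eta,V\eta\rangle$. Consider the probability measure proportional to $e^{-U}$ on the configurations in $(2\mathbb Z)^{\mathbb Z}$ that vanish outside $[-n,n]$. We denote by $\gamma$ its limit as $n\to\infty$, and set
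$$\sigma^2=\sum_x\mathbb E_\gamma[\eta(0)\eta(x)].$$
We check in Section 3 that $\gamma$ exists and that $0<\sigma<\infty$. A *$\gamma$-walk* is a process whose sequence of increments has law $\gamma$.

We use the following facts from Tóth and Werner (1998); see also Kosygina and Peterson (2025), Section 2.1. The true self-repelling motion $\mathfrak X$ is continuous and has a jointly continuous occupation density $\mathfrak L(t,x)$. For $h>0$, the time $T(x,h)=\inf\{t:\mathfrak L(t,x)>h\}$ is finite. For finitely many points $(x,h)$, the curves $y\mapsto\mathfrak L(T(x,h),y)$, $y\ge x$, are standard Brownian motions started from $h$, reflected at zero while $y<0$ and absorbed at zero when $y\ge0$. They are independent until they meet, and then coalesce.

We need to restart the walk and to force its returns.

**Definition 2.1.** Let $J$ be a finite interval of sites, $X_0\in J$, and $\eta^0:\mathbb Z\to\mathbb Z$ a bounded function. The *confined walk* jumps from the sites of $J$ according to (1.1), with
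$$\eta_n(x)=\eta^0(x)+\mathbf 1_J(x)\big[L_n(x+\tfrac12)-L_n(x-\tfrac12)\big].$$
When it leaves $J$, it steps back at once.

By Section 4, this walk crosses every edge adjacent to a site of $J$ infinitely often.

**Definition 2.2.** An interval $I\subset J$ is *$N$-regular* if $|I|\le N$, $X_0\notin I$, $\eta^0$ takes even values on $I$, and $\sup_{\mathbb Z}|\eta^0|\le(\log N)^{5/9}$.

A quantity is *negligible* if it is $O(N^{-D})$ for every $D$, uniformly in all the data other than $V$ and the exponent $\delta$ below. The constants $c,C>0$ may change from line to line.

### 2.2. Statements

The first theorem describes a single profile.

**Theorem 2.3.** *Fix $\delta\in(0,1)$. Consider a confined walk and an $N$-regular interval $I$ with right end $y$. Let $\tau$ be the time of the $k$th crossing of an edge $z\ge y+\frac12$, for some $k\ge1$.*

*On an extension of the probability space, there is a sequence $\zeta$ with law $\gamma$, independent of the sequence of steps made from the sites $>y$ before $\tau$, such that the following holds outside an event of negligible probability. If $x\in I$ and $N^\delta\le L_\tau\le N$ on all the edges of $(x,y+\frac12]$, then $|\eta_\tau(x)|\le\log N$. If, in addition, $x$ is at distance at least $N^\delta$ from the ends of $I$, then $\eta_\tau(x)=\zeta(x)$.*

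Thus the profile stays within $3N^\delta\log N$ of a $\gamma$-walk as long as it lies in $[N^\delta,N]$. The mirror statement holds by symmetry.

The second theorem is the main result.

**Theorem 2.4.** *Under (1.2), the walk (1.1) almost surely visits every site infinitely often. Moreover,*
$$\big((\sigma/n)^{2/3}X_{\lfloor nt\rfloor}\big)_{t\ge0}\ \Longrightarrow\ (\mathfrak X(t))_{t\ge0}$$
*for the topology of locally uniform convergence.*

### 2.3. Illustration

Suppose the walk is repelled with strength $b$ by the adjacent edges and with strength $a$ by the next ones. Then $\widehat V(\vartheta)=a+b+2a\cos\vartheta$, and (1.2) reads $-b/3<a<b$. This is the region conjectured in Erschler, Tóth and Werner (2012a).

In that example, (1.2) forces $V(0)>\sum_{x\ne0}|V(x)|$, so the largest gradient is always pushed back toward zero. This mechanism is no longer available for longer ranges. For instance, $V=(a,-4a,1+6a,-4a,a)$ satisfies (1.2) for all $a\ge0$, but violates the inequality when $a>1/4$. Theorem 2.4 applies to it all the same.

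## 3. The walk as a dynamics for a Gibbs measure

### 3.1. Passages and reflections

Let $\hat\eta_n(x)$ be the value of $\eta(x)$ just after the last step from $x$, or $\eta^0(x)$ if there has been none. Thus $\hat\eta_n=\eta_n$ except at $X_n$.

Suppose the walk arrives at $x\in J$ moving in the direction $d=\pm1$, so that $\eta(x)=\hat\eta(x)-d$. Either it *passes*, and $\hat\eta$ is unchanged, or it is *reflected*, and $\hat\eta$ becomes $\hat\eta-2d\mathbf 1_x$. We have
$$U(\hat\eta-2d\mathbf 1_x)-U(\hat\eta)=-2d(V\eta)(x).$$
Hence (1.1) says that *the two outcomes have probabilities proportional to $e^{-U}$*. This is a lifted chain in the sense of Diaconis, Holmes and Neal (2000). On a regular interval, $\hat\eta$ takes even values.

### 3.2. Transfer operator

Let $A_B=2\mathbb Z\cap[-B,B]$, with $A_\infty=2\mathbb Z$.

**Lemma 3.1.** *For $B$ large enough, including $B=\infty$, there is a Markov kernel $Q_B(u;v)$ from $A_B^R$ to $A_B$ with the properties below. We use it to draw $\omega(x)$ given $(\omega(x+1),\dots,\omega(x+R))$, from right to left, and we write $\gamma_B(\omega_{[p,q]}\mid\omega_{>q})$ for the resulting law.*

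1. *For $p+R\le x\le q$, a change of $\omega(x)$ multiplies $\gamma_B(\omega_{[p,q]}\mid\omega_{>q})$ by the same factor as $e^{-U}$.*
2. *$Q_B(u;v)\ge ce^{-C(|u|^2+v^2)}$. The chain of blocks of length $R$ has a stationary law $\pi_B$. Its law after $j$ steps from $u$ is within $Ce^{-cj+C|u|^2}$ of $\pi_B$ in total variation.*
3. *$\sum_v|Q_B(u;v)-Q_\infty(u;v)|\le Ce^{-cB^2+C|u|^2}$.*
4. *For $B=\infty$, the stationary sequence has law $\gamma$, and $\pi_\infty(u)\le Ce^{-c|u|^2}$.*

*Proof.* By the Fejér–Riesz theorem, $\widehat V(\vartheta)=c_V+|\sum_{j=0}^Rg_je^{ij\vartheta}|^2$ with $c_V>0$ and real $g_j$. On bounded functions of $u\in(2\mathbb Z)^R$, define
$$\mathcal T_BF(u)=\sum_{u_0\in A_B}t(u_0,u)F(u_0,\dots,u_{R-1}),\qquad t(u_0,u)=e^{-c_Vu_0^2/2-(\sum_jg_ju_j)^2/2}.$$
The kernel of $\mathcal T_\infty^R$ lies between $e^{-C(|u|^2+|u'|^2)}$ and $e^{-c|u'|^2}$. This operator is therefore compact, with a strictly positive kernel. By Jentzsch's theorem [Schaefer (1974), Section V.6], $\mathcal T_\infty$ has a simple positive eigenvalue with a positive eigenfunction, and the rest of its spectrum lies in a smaller disc.

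Since $\|\mathcal T_B-\mathcal T_\infty\|\le Ce^{-cB^2}$, the spectral gap persists uniformly for large $B$. The leading pair $(\lambda_B,\psi_B)$ is within $Ce^{-cB^2}$ of $(\lambda_\infty,\psi_\infty)$. The eigenvalue equation for $\mathcal T_B^R$ gives $ce^{-C|u|^2}\le\psi_B(u)\le C$.

Set
$$Q_B(u;u_0)=\frac{t(u_0,u)\,\psi_B(u_0,\dots,u_{R-1})}{\lambda_B\psi_B(u)}.$$
The factors $\psi_B$ telescope, which gives (1). The spectral gap and the bounds above give (2) and (3). The finite-volume measures defining $\gamma$ are products of the weights $t$, so the gap also gives their convergence. The bound on $\pi_\infty$ follows from the upper bound on the kernel. $\square$

The measure $\gamma$ is invariant under sign change and under reflection. It is exponentially mixing, with Gaussian tails. Sums of centered local functions with finite moments of all orders therefore satisfy the invariance principle [Oodaira and Yoshihara (1972)]. A sum of $m$ such terms has $p$th moment $O(m^{p/2})$ for every $p\ge 2$ [Yokoyama (1980)].

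Given the other sites, the variables indexed by $(R+1)\mathbb Z$ are independent and nondegenerate. Hence $\sigma>0$.

### 3.3. A Poincaré inequality

**Lemma 3.2.** *Let $r\ge B\ge2$. Let $\mu$ be proportional to $e^{-U}$ on $A_B$-valued configurations of an interval of at most $r$ sites, with fixed boundary values. Then*
$$\operatorname{Var}_\mu G\le r^2e^{CB^{3/2}}\sum_{x,\omega}\big[\mu(\omega)\wedge\mu(\omega-2\mathbf 1_x)\big]\big[G(\omega)-G(\omega-2\mathbf 1_x)\big]^2.$$

*Proof.* We use canonical paths, with the encoding of Jerrum and Sinclair (1989). Fix $\omega,\omega'$ and set $d=\omega'-\omega$. Let $\ell=\lceil\sqrt B\rceil$ and
$$\varphi_t(x)=\tfrac\pi2\min\{1,(t-x)_+/\ell\}.$$
As $t$ increases through $B^{-1}\mathbb Z$, round $\omega+d\sin^2\varphi_t$ to even integers, and interpolate by single moves. This gives a coordinatewise monotone path from $\omega$ to $\omega'$, of length at most $rB$. Each configuration $\zeta$ on it differs from some $\omega+d\sin^2\varphi_t$ by $O(1)$, on at most $\ell+2$ consecutive sites.

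Let $\zeta'=\omega+\omega'-\zeta$. Then
$$U(\zeta)+U(\zeta')-U(\omega)-U(\omega')=-\langle d\sin^2\varphi_t,V(d\cos^2\varphi_t)\rangle+O(B\ell).$$
With $v=d\sin\varphi_t\cos\varphi_t$, the scalar product equals
$$\langle v,Vv\rangle+\tfrac12\sum_{x,y}V(x-y)d(x)d(y)\sin^2(\varphi_t(x)-\varphi_t(y))\ge-CB^2/\ell.$$
Thus $\mu(\omega)\mu(\omega')\le e^{CB^{3/2}}\mu(\zeta)\mu(\zeta')$.

Given $\zeta$, the pair $(\omega,\omega')$ is determined by $\zeta'$, $t$, and the values of $\omega$ on the $\ell+2$ sites above. The pairs whose path visits $\zeta$ therefore have total weight at most $re^{CB^{3/2}}\mu(\zeta)$. Apply this to the endpoint of smaller mass of each move, and use the Cauchy–Schwarz inequality along the paths. $\square$

## 4. A priori bound for the gradient

Let $\nu_n(x)$ be the number of steps made from $x$ before time $n$. This section proves the following.

**Proposition 4.1.** *There are constants $c_0,c,C>0$ such that, for any confined walk with $\sup|\eta^0|\le c_0B$, any $x\in J$ and any $k\ge1$,*
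$$\mathbb P\big(|\eta_n(x)|>B\text{ for some }n\text{ with }\nu_n(x)\le k\big)\le Cke^{-cB^2}.$$

If exactly one of the two edges at $x\in J$ were crossed infinitely often, $|\eta_n(x)|$ would grow linearly with $\nu_n(x)$. The proposition excludes this, so all the edges are crossed infinitely often.

In this section, we do not count the steps back into $J$. For $x\in J$, let $\xi_n(x)$ be twice the difference between the numbers of right and left steps made from $x$. Set $\xi_n=0$ outside $J$. Then $|\eta_n-\eta^0-\xi_n|\le2$ and, for $x,x+1\in J$,
$$\big|\nu_n(x+1)-\nu_n(x)-\tfrac12(\xi_n(x)+\xi_n(x+1))\big|\le2.\tag{4.1}$$
We write
$$f_n=|(V\xi_n)(X_n)|,\qquad m_n(x)=\max_y\frac{|\xi_n(y)|}{(1+|y-x|)^{10}}.$$
If the Lipschitz constant of $\log w$ is small enough, then (1.2), applied to $\sqrt w\,v$, gives
$$\langle wv,Vv\rangle\ge c\|v\|_w^2,\qquad\text{where }\|v\|_w^2=\sum_xw(x)v(x)^2.\tag{4.2}$$
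In particular, *a sequence $v$ of polynomial growth with $v(x)(Vv)(x)=0$ for all $x$ vanishes*.

### 4.1. Pathwise coercivity

The next two lemmas hold for every nearest-neighbor path.

**Lemma 4.2.** *For every $K$, there are $\ell,\varepsilon,A_0>0$ with the following property. Suppose that $A=|\xi_s(x)|\ge A_0$, that $\lceil A/8\rceil$ steps are made from $x$ during $[s,t)$, and that $m_n(x)\le KA$ on $[s,t]$. Then*
$$\sum_{s\le n<t,\ |X_n-x|\le\ell}f_n\ge\varepsilon A^2.$$

*Proof.* Otherwise there is a sequence of counterexamples with $x=0$, $A,\ell\to\infty$ and $\varepsilon\to0$. By (4.1), at most $CKA(1+|y|)^{11}$ steps are made from $y$. Give each of them the duration $A^{-1}(1+|y|)^{-13}$. The total duration is then bounded above and below. After interpolation, $\xi(y)/A$ and $(\nu(y)-\nu_s(y))/A$ are Lipschitz functions of time, with constant $2(1+|y|)^{13}$.

Along a subsequence, $J$ converges to an interval $\bar J$, possibly infinite, and these functions converge to $\bar\xi(y)$ and $\bar\nu(y)$. The limits satisfy $|\bar\xi'(y)|\le2\bar\nu'(y)$ and
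$$\int|(V\bar\xi)(y)|\,d\bar\nu(y)=0.\tag{4.3}$$
At almost every time, $(V\bar\xi)(y)\ne0$ therefore implies $\bar\xi'(y)=0$. At almost every time, $(V\bar\xi)(y)=0$ implies $(V\bar\xi')(y)=0$. In both cases $\bar\xi'(y)(V\bar\xi')(y)=0$, so $\bar\xi'=0$ by (4.2).

By (4.1), $\bar\nu(y)$ is then the same for all $y\in\bar J$, with final value $1/8$. Thus (4.3) gives $V\bar\xi=0$ on $\bar J$, while $\bar\xi=0$ outside $\bar J$. Hence $\bar\xi=0$, which contradicts $|\bar\xi(0)|=1$. $\square$

**Lemma 4.3.** *Let $w(x)=(1+\kappa|x-x_0|)^{-6}$, with $\kappa\le1$. With $C$ independent of $\kappa$,*
$$\sum_{s\le n<t}w(X_n)m_n(X_n)\le C\sum_{s\le n<t}w(X_n)(f_n+1)+C\|\xi_t\|_w^2.$$

*Proof.* Let $a(y,j)$ be the value of $|\xi(y)|$ after $j$ steps from $y$. It changes by at most $2$ with each step. Set $S=\sum_{s\le n<t}w(X_n)|\xi_n(X_n)|$. With $\max\emptyset=0$, set also
$$a^*(x,i)=\max\Big\{\frac{a(y,j)}{(1+|x-y|)^{10}}:\ \nu_s(y)\le j\le\nu_t(y),\ |j-i|\le2(1+|x-y|)a(y,j)\Big\}.$$

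*First step.* We claim that
$$\sum_{x,i}w(x)a^*(x,i)\le C(S+\|\xi_t\|_w^2).\tag{4.4}$$
For a site $y$ and a dyadic $A\ge2$, choose a maximal $A$-separated set of indices $j\in[\nu_s(y),\nu_t(y)]$ with $A\le a(y,j)<2A$. Let $n(y,A)$ be its cardinality. On each of the disjoint intervals $[j,j+A/4]$, we have $A/2\le a\le3A$. Either such an interval lies in $[\nu_s(y),\nu_t(y))$, or it contains $\nu_t(y)$. Hence
$$\sum_{y,A}w(y)A^2n(y,A)\le C(S+\|\xi_t\|_w^2).$$
At the site $x$, each chosen index accounts for at most $C(1+|x-y|)A$ values of $i$, each with $a^*\le2A(1+|x-y|)^{-10}$. Since $w(x)\le(1+|x-y|)^6w(y)$, (4.4) follows.

*Second step.* For $n\in[s,t]$ and $x\in J$,
$$m_n(x)\le a^*(x,i)\qquad\text{whenever }|i-\nu_n(x)|\le|\xi_n(x)|.\tag{4.5}$$
Indeed, suppose $m_n(x)>0$ and let $y$ attain the maximum. Then $|\xi_n|\le|\xi_n(y)|$ between $x$ and $y$. By (4.1), $|\nu_n(y)-\nu_n(x)|\le2|x-y||\xi_n(y)|$.

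*Third step.* Fix $K$, and take $A_0\ge16$ in Lemma 4.2. Divide the steps made from $x$ into successive blocks. A block that starts with $|\xi(x)|=A$ has one step if $A<A_0$, and $\lceil A/8\rceil$ steps otherwise. In the second case, $A/2\le|\xi(x)|\le2A$ throughout the block. An incomplete last block contributes at most $Cw(x)\xi_t(x)^2$ to $S$.

For a complete block with $A\ge A_0$, either Lemma 4.2 applies, or (4.5) gives $a^*(x,i)\ge Ka(x,i)/2$ for all its indices. Therefore
$$S\le C_K\sum_nw(X_n)(f_n+1)+C\|\xi_t\|_w^2+\frac2K\sum_{x,i}w(x)a^*(x,i).$$
For large $K$, the last term is absorbed by means of (4.4). The result follows from (4.4) and (4.5). $\square$

### 4.2. Proof of Proposition 4.1

*First step.* Let $d_n=X_{n+1}-X_n$ and $u_n=(d_n\Delta_n)_+$. At step $n$, the weighted energy $\frac12\langle w\xi,V\xi\rangle$ changes by
$$w(X_n)\big[2d_n(V\xi_n)(X_n)+O(\kappa m_n(X_n))+O(1)\big].$$
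Moreover, $d_n(V\xi_n)(X_n)\le-f_n+2u_n+C(1+c_0B)$. We sum over $n$, apply Lemma 4.3 and (4.2), and fix $\kappa$ small. This gives
$$\|\xi_t\|_w^2+\sum_{s\le n<t}w(X_n)|\xi_n(X_n)|\le C\|\xi_s\|_w^2+C\sum_{s\le n<t}w(X_n)(u_n+1+c_0B).\tag{4.6}$$

*Second step.* We may assume that $B$ is large. Let $t$ be the first time at which $|\xi_t(y)|>b:=B/2+|y-x|$ for some $y$, and center $w$ at this $y$. For a large constant $\Gamma$, let $s_0$ be the first time at which $\nu(y)$ equals $j=(\nu_t(y)-\lceil\Gamma b\rceil)_+$.

Up to time $t$, we have $|\xi(y')|\le b+|y'-y|+2$ for all $y'$. Thus (4.1) gives $\sum_{s_0\le n<t}w(X_n)\le C\Gamma b$. We claim that, for a small constant $\varepsilon$,
$$\sum_{s_0\le n<t}w(X_n)u_n\ge\varepsilon b^2.\tag{4.7}$$

Suppose not. If $c_0$ is small and $B$ is large in terms of $\Gamma$ and $\varepsilon$, the last sum in (4.6) is at most $2\varepsilon b^2$. Since $\|\xi_t\|_w^2\ge b^2$, we get $\|\xi_s\|_w^2\ge cb^2$ for every $s\in[s_0,t]$. As $\xi_0=0$, this forces $j>0$. It also shows that, at each such time, some site within a fixed distance $\ell_1$ of $y$ has $|\xi_s|\ge cb$.

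Divide $[s_0,t]$ into intervals containing $\lceil\Gamma_1b\rceil$ steps from $y$. By (4.1), a fixed $\Gamma_1$ ensures that, in each interval, at least $b$ steps are made from each site of $J$ within distance $\ell_1$ of $y$. Each interval then contributes at least $cb^2$ to the left-hand side of (4.6), taken with $s=s_0$. The right-hand side is at most $Cb^2$. This is a contradiction for large $\Gamma$.

*Third step.* Given the past, $e^{u_n}$ has mean at most $2$. Hence $e^{w(X_n)u_n}$ has conditional mean at most $e^{w(X_n)}$. For fixed $y$ and $j$, the time $s_0$ is a stopping time. The maximal inequality for the associated exponential supermartingale bounds the probability of (4.7) by $e^{-\varepsilon b^2+C\Gamma b}$.

If $\nu_t(x)\le k$, then $j\le k+C(1+|y-x|)b$ by (4.1). Summing over $j$ and $y$ completes the proof. $\square$

## 5. Local equilibrium

We work in the setting of Theorem 2.3, with
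$$B=(\log N)^{3/5},\qquad r=\lceil\log^2N\rceil.$$
Thus $e^{CB^{3/2}}=N^{o(1)}$, whereas $e^{-cB^2}$ is negligible.

Let $\tau(q,k)$ be the time of the $k$th crossing of $q+\frac12$. The direction of this crossing is determined by the parity of $k$, and we call $k$ leftward or rightward accordingly. At any time, let $\mathcal R_q$ consist of $(\hat\eta(x))_{x>q}$ and of the sequence of steps made so far from the sites $>y$.

**Proposition 5.1.** *Let $q_0\in I$ be at distance at least $N^\delta/4$ from the ends of $I$, and let $N^\delta\le k_0\le N$. At time $\tau(q_0,k_0)$, the conditional law of $\hat\eta(q_0-R)$ given $\mathcal R_{q_0-R}$ is given by $Q_\infty$, up to a negligible error in expected total variation.*

### 5.1. Truncation and conditional entropies

Let $W$ be an interval centered at $q_0$, of length $N^{o(1)}$, to be specified in Section 5.4. Inside $W$, replace by a passage any reflection that would take $\hat\eta$ out of $A_B$. By Proposition 4.1, this *truncated walk* agrees with the original one up to $\tau(q_0,k_0)$, outside a negligible event. We use it until the last paragraph of Section 5.4.

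The local times of the edges of $W$ now differ by at most $b=3B|W|$ at all times. The walk cannot stay outside $W$ forever, by Section 4, so all these edges are crossed infinitely often. All the sites below lie in $W$, and all the crossing indices are $k_0+O(N^{o(1)})$.

Let $\mathcal H(p,q,k)$ be the expected relative entropy, with respect to $\gamma_B(\cdot\mid\hat\eta_{>q})$, of the conditional law of $\hat\eta_{[p,q]}$ given $\mathcal R_q$ at time $\tau(q,k)$. Set
$$\theta(q,k)=\mathcal H(q-R,q,k).$$
By Lemma 3.1(2), $\theta\le CB^2$.

We use the following *screening property*. While the walk stays on the sites $>x+R$, its transition probabilities depend only on $\mathcal R_x$, and $\hat\eta$ does not change on the sites $\le x+R$.

**Lemma 5.2.** *For $p\le q-R$,*
$$\mathcal H(p,q,k)\le\sum_{x=p}^q\ \sum_{|j-k|\le b}\theta(x,j).\tag{5.1}$$
*If $k$ is rightward, then*
$$\mathcal H(p,q,k+1)\le\mathcal H(p,q,k)+\theta(q,k+1).\tag{5.2}$$

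*Proof.* By the chain rule, $\mathcal H(p,q,k)$ is $\theta(q,k)$ plus the sum, over $p\le x<q-R$, of the conditional relative entropies of $\hat\eta(x)$ given $\mathcal R_x$.

At time $\tau(q,k)$, the variable $\mathcal R_x$ determines $j=L(x+R+\frac12)$, and $|j-k|\le b$. Since time $\tau(x+R,j)$, the walk has stayed on the sites $>x+R$. By screening, the conditional law of $\hat\eta(x)$ is a mixture of its conditional laws at time $\tau(x+R,j)$, all with the same reference law. By convexity, the contribution of $j$ is at most $\theta(x+R,j)$. This proves (5.1).

For the same reason, the conditional relative entropy of $\hat\eta_{[p,q-R]}$ given $\mathcal R_{q-R}$ does not increase during an excursion to the right of $q$. At the end of the excursion, the remaining $R$ sites contribute at most $\theta(q,k+1)$. This proves (5.2). $\square$

### 5.2. Entropy balance

For $x\ge p+R$, the *$p$-state* of a visit to $x$ consists of $x$, $L(x+\frac12)$, $(\eta(x'))_{x'\ge p}$, and the sequence of steps made from the sites $>y$. A state $s$ determines the probability $\alpha$ of stepping right.

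Let $m_\pm$ be the expected number of visits in state $s$ at which the walk has arrived moving in the direction $\pm$, and let $m=m_++m_-$. The *dissipation* of $s$ is
$$D(s)=m_+\log\frac{m_+}{\alpha m}+m_-\log\frac{m_-}{(1-\alpha)m}\ge0.$$
When truncation makes $\alpha$ equal to $0$ or $1$, only one arrival direction is possible, and $D(s)=0$. By the log-sum inequality, if $p\le p'\le x-R$, the dissipation of a $p'$-state is at most the total dissipation of the $p$-states that extend it.

For leftward $k$, let $\mathcal D(p,q,k)$ be the total dissipation of the $p$-states at the sites of $[p+R,q]$ for which $L(q+\frac12)=k$. These are the states met between $\tau(q,k)$ and $\tau(q,k+1)$.

During this excursion, $\mathcal R_q$ is constant. Condition on it, and write $\mu=\gamma_B(\cdot\mid\hat\eta_{>q})$ on $A_B^{[p,q]}$. Let $\mu(\omega)f_z^\pm(\omega)$ be the expected number of crossings of $z$ in the direction $\pm$ with $\hat\eta_{[p,q]}=\omega$, the two end crossings included. For $x\in[p+R,q]$ and $\omega'=\omega-2\mathbf 1_x$, Section 3.1 and Lemma 3.1(1) give
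$$f^+_{x+1/2}(\omega)=f^-_{x-1/2}(\omega')=\frac{\mu(\omega)f^+_{x-1/2}(\omega)+\mu(\omega')f^-_{x+1/2}(\omega')}{\mu(\omega)+\mu(\omega')}.\tag{5.3}$$
Terms with a value outside $A_B$ are omitted. The dissipation at $x$ is exactly the decrease of $\sum\mu f\log f$ under this averaging.

**Lemma 5.3.** *If $k_1$ is leftward and $k_1\le k_2$, then*
$$\sum_{\substack{k_1\le k\le k_2\\ k\text{ leftward}}}\mathcal D(p,q,k)\le\mathcal H(p,q,k_1)+\sum_{k_1-b\le j\le k_2+b}\big[\theta(q,j)+\theta(p+R-1,j)\big].$$

*Proof.* Let $z=p+R-\frac12$. The sum over $x$ telescopes:
$$\mathcal D(p,q,k)=\mathcal H(p,q,k)-\mathcal H(p,q,k+1)+\mathbb E\sum_\omega\mu\,\big[f_z^+\log f_z^+-f_z^-\log f_z^-\big].$$
Each leftward crossing of $z$ is followed by a rightward one with the same $\hat\eta$ on $[p+R,q]$. The measures $\mu f_z^\pm$ thus have the same marginal on $[p+R,q]$. By the chain rule, the last term is at most the expected conditional relative entropy, under $\mu f_z^+$, of the first $R$ sites given the others.

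At a rightward crossing of $z$, given $\mathcal R_{p+R-1}$, the index $j$ of that crossing and the value $k=L(q+\frac12)$ determine each other. The sum over $k$ of these conditional entropies is therefore at most $\sum_j\theta(p+R-1,j)$. The other terms telescope by (5.2). $\square$

### 5.3. Dissipation controls entropy

**Lemma 5.4.** *There is $K_N=N^{o(1)}$ such that, for leftward $k$,*
$$\theta(q,k)+\theta(q,k+1)\le K_N\big[\mathcal D(q-r,q,k)+e^{-cr}\big].$$

*Proof.* Take $p=q-r$ and condition on $\mathcal R_q$. Let $D$ be the conditional total dissipation, and let $\|\cdot\|$ be the norm of $L^2(\mu)$. Relative entropy dominates the squared Hellinger distance. Thus (5.3) gives
$$\sum_{x,\pm}\Big\|\sqrt{f^\pm_{x+1/2}}-\sqrt{f^\pm_{x-1/2}}\Big\|^2\le D,$$
and, for each $x\in[p+R,q]$,
$$\sum_\omega\mu(\omega)\Big(\sqrt{f^+_{x-1/2}(\omega)}-\sqrt{f^-_{x-1/2}(\omega-2\mathbf 1_x)}\Big)^2\le D.$$

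Let $g_z^\pm$ be the square root of the marginal density of $f_z^\pm$ on $[p+R,q]$. By convexity, the first inequality holds with $g$ in place of $\sqrt f$. So does the second when $x\ge p+2R$, because $\omega(x)$ does not then affect the conditional law of the discarded sites.

As seen in Lemma 5.3, $g_z^+=g_z^-$ at $z=p+R-\frac12$. Let $G$ be either of the two functions $g^\pm_{q+1/2}$. All the $g_z^\pm$ are then within $2\sqrt{rD}$ of $G$. For $x\ge p+2R$, it follows that
$$\sum_\omega\big[\mu(\omega)\wedge\mu(\omega-2\mathbf 1_x)\big]\big[G(\omega)-G(\omega-2\mathbf 1_x)\big]^2\le CrD.$$
Let $G_0$ be the conditional expectation of $G$ given the block $\omega_{[p+R,p+2R)}$. Lemma 3.2 gives $\|G-G_0\|^2\le N^{o(1)}D$.

By Lemma 3.1(2), the conditional law of this block given $\omega_{[q-R,q]}$ has density $1+O(e^{-cr})$ with respect to $\pi_B$. The marginal density of $G_0^2$ on $[q-R,q]$ is therefore $\|G_0\|^2(1+O(e^{-cr}))$. Since $\|G\|=1$, the marginal density $F$ of $G^2$ on $[q-R,q]$ satisfies
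$$\|\sqrt F-1\|\le2\|G-G_0\|+Ce^{-cr}.$$
Finally $F\le e^{CB^2}$, so $\sum\mu F\log F\le CB^2\|\sqrt F-1\|^2$. Averaging over $\mathcal R_q$ gives the result. $\square$

### 5.4. Proof of Proposition 5.1

Let $K=3rK_N$ and $i_*=\lceil(K+1)r\rceil$, and take $W$ of radius $2r(i_*+1)$. For $0\le i\le i_*$, define
$$\mathcal B_i=\{(x,j):|x-q_0|\le2ri,\ |j-k_0|\le5bi\},\qquad S_i=\sum_{(x,j)\in\mathcal B_i}\theta(x,j).$$
Fix $i<i_*$ and set $p=q_0-2r(i+1)$ and $q=q_0+2r(i+1)$. Choose a leftward index $k_1$ within $1$ of $k_0-(5i+3)b$, and let $k_2=k_0+(5i+1)b$.

Apply Lemma 5.4 to each term of $S_i$, and refine all the states to $p$-states. Each $p$-state is counted at most $r$ times, and those that occur have $k_1\le L(q+\frac12)\le k_2$. Hence
$$S_i\le rK_N\sum_{\substack{k_1\le k\le k_2\\k\text{ leftward}}}\mathcal D(p,q,k)+e^{-cr}.$$
Now apply Lemma 5.3 and (5.1). Each of the three resulting sums only involves points of $\mathcal B_{i+1}\setminus\mathcal B_i$. Therefore
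$$S_i\le K(S_{i+1}-S_i)+e^{-cr}.$$
Iteration gives
$$\theta(q_0,k_0)=S_0\le\Big(\frac K{K+1}\Big)^{i_*}S_{i_*}+e^{-cr}.$$
This is negligible, because $S_{i_*}=N^{o(1)}$.

Pinsker's inequality gives the proposition for the truncated walk, with $Q_B$ in place of $Q_\infty$. For any fixed $\varepsilon>0$, Proposition 4.1 shows that, outside a negligible event, the two walks agree and $|\hat\eta|\le\varepsilon B$ on $W$. For small $\varepsilon$, Lemma 3.1(3) then allows us to replace $Q_B$ by $Q_\infty$. $\square$

### 5.5. Proof of Theorem 2.3

By Proposition 4.1, outside a negligible event, $|\eta_\tau(x)|\le B\le\log N$ at all the sites considered in the theorem.

Reveal $\hat\eta_\tau(x)$ from right to left. Suppose that $x$ is at distance at least $N^\delta/2$ from the ends of $I$. As in the proof of (5.1), on the event $L_\tau(x+R+\frac12)=j$, the conditional law of $\hat\eta_\tau(x)$ given $\mathcal R_x$ is a mixture of its conditional laws at time $\tau(x+R,j)$. The sum of the errors of Proposition 5.1, over $x$ and over $j\in[N^\delta,N]$, is negligible.

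We may therefore couple the revealed values, one at a time, with a $Q_\infty$-chain, as long as the heights lie in $[N^\delta,N]$. This chain starts from a block bounded by $B$. By Lemma 3.1(2), after $N^\delta/2$ steps it agrees, outside a negligible event, with a stationary sequence independent of the initial conditioning. $\square$

## 6. Long-time estimates

From now on, $\delta=1/100$. The walk starts from $0$ with $\eta^0=0$ and is confined to $[-n^2,n^2]$.

Theorem 2.3 gives no information where a profile is low, or where two profiles are close. The two propositions of this section deal with these situations.

### 6.1. The first passage leaves a thick profile

**Proposition 6.1.** *Let $x>0$, and let $\tau$ be the first crossing of $\lfloor xn\rfloor+\frac12$. Then*
$$\lim_{\varepsilon\to0}\limsup_{n\to\infty}\frac1n\,\mathbb E\,\#\{\text{edges }z\in(0,xn):L_\tau(z)\le\varepsilon\sqrt n\}=0.$$

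*Proof. First step.* A *trial at level $H$* starts at an edge $z$ with $L_\tau(z)\in[H,2H]$. It *succeeds* if, for $0\le i\le(MH)^2$, the height $L_\tau(z-i)$:

- exceeds $H/2$;
- exceeds $2H$ when $i\ge H^2$;
- lies in $[MH,2MH]$ when $i\ge(MH)^2/2$.

The corresponding Brownian event has probability at least $2c_1/M$, with $c_1$ independent of the large integer $M$. Fix $M$ with $c_1M\ge4$.

Apply Theorem 2.3 with $N=H^3$, together with the invariance principle. For $H\ge H_0$ and $z>(MH)^2+1$, we get
$$\mathbb P(E\cap\{\text{success}\})\ge\frac{c_1}M\,\mathbb P(E)-H^{-10}.\tag{6.1}$$
This holds for any event $E\subset\{L_\tau(z)\in[H,2H]\}$ determined by the profile to the right of $z$. It holds equally for any other confining interval, and for any crossing time of an edge $\ge z$.

*Second step.* Let $O(H)$ be the expected number of edges of $(0,xn)$ with height in $[H,2H]$. Perform successive trials from right to left. End each one when its outcome is known, but not before $H^2$ edges have been used. Start the next one at the first opportunity.

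Every edge counted by $O(H)$ is among the first $H^2$ edges of a trial. Every success provides at least $(MH)^2/2$ edges counted by $O(MH)$. At most $M^2+2$ trials are too close to the origin for (6.1). Thus
$$O(MH)\ge2\,O(H)-C(H^2+n/H).$$
Iterating up to the level $\sqrt n$ gives $O(H)\le Cn[(H/\sqrt n)^c+1/H]$. Summing over dyadic $H$, the heights in $[h_0,\varepsilon\sqrt n]$ occupy at most $Cn(\varepsilon^c+1/h_0)$ edges on average.

*Third step.* It remains to treat bounded heights. Let $E_y$ be the event that $L_\tau\le h_1$ on the edges $y+\frac12,\dots,y+2R+\frac12$. By Proposition 4.1, the probability that $L_\tau(y+\frac12)\le h_0$ and $E_y$ fails tends to $0$ as $h_1\to\infty$, uniformly in $y$ and $n$. It is thus enough to prove, for fixed $h_1$, that
$$\sum_{0<y<xn-2R}\mathbb P(E_y)=o(n).\tag{6.2}$$

Fix a large odd $K>2h_1$ and an integer $i$, and suppose that $y$ is large in terms of both. Consider an auxiliary walk confined to $[-n^2,y-R-1]$, stopped at its $K$th crossing of $y-R-\frac12$. By (6.1) and induction, consecutive trials at the levels $K,MK,\dots,M^{i-1}K$ all succeed with probability at least $p_i=(c_1/2M)^i$.

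By Proposition 4.1, at the cost of half this probability, we may also require $|\eta|\le C\sqrt i$ at all times on the last $R$ sites of its interval. Call such an auxiliary path *favorable*.

Let $\mathsf w$ be a possible sequence of steps of the original walk from the sites $>y$ up to $\tau$, for which $E_y$ holds. The transition probabilities at the sites $>y+R$ are determined by $\mathsf w$. Their product is at least $\mathbb P(\mathsf w)$.

From $\mathsf w$ and a favorable auxiliary path, build a full path as follows:

- on the sites $<y-R$, follow the auxiliary path;
- at the sites $y-R,\dots,y-1$, always pass;
- at $y$, step left $(K-1)/2$ times, and then always right;
- on the sites $>y$, follow $\mathsf w$.

The passing sites keep $\hat\eta=0$, so the steps from the sites $<y-R$ have their auxiliary probabilities. The number of steps from $[y-R,y+R]$ is bounded in terms of $K$ and $h_1$. The product of their probabilities is at least $e^{-C\sqrt i}$.

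Sum over $\mathsf w$ and over favorable paths. With probability at least $\frac12e^{-C\sqrt i}p_i\,\mathbb P(E_y)$, the edge $y+\frac12$ has height at most $h_1$ and the next $M^{2i}$ edges to its left have heights above $h_1$. Two such values of $y$ are at least $M^{2i}$ apart. Since $p_iM^{2i}\ge2^i$,
$$\limsup_n\frac1n\sum_y\mathbb P(E_y)\le Ce^{C\sqrt i}2^{-i}.$$
Letting $i\to\infty$ proves (6.2). $\square$

### 6.2. No fast crossing of a high interval

In the rest of the paper, $N=n^2$, so that $N^\delta=n^{0.02}$.

**Proposition 6.2.** *Let $u<v$ with $0\notin[u,v]$, and let $\varepsilon>0$. With probability tending to one, the walk never crosses $[un,vn]$ from left to right in at most $n^{1.1}$ steps while the heights on this interval lie in $[\varepsilon\sqrt n,\sqrt n/\varepsilon]$.*

*Proof. First step.* Let $[a,b]$ be the interval of sites obtained by removing $R+1$ sites at each end. We record configurations on $[a-R,b+R]$, with the marginal of $\gamma$ as reference. Set
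$$\lambda=n^{-1.1},\qquad m=\lfloor\lambda^{-3/8}\rfloor,\qquad\rho_x(\omega)=\frac{\gamma(\omega-2\mathbf 1_x)}{\gamma(\omega)}.$$
Under $\gamma$, the function $\rho_x$ is local, with mean one and finite moments of all orders. Call $\omega$ *good* if $|\omega|\le B$ and the average of $\rho_x$ over any $m$ consecutive sites of $[a,b]$ is at least $1-m^{-1/3}$.

Apply Theorem 2.3 on both sides of each of the polynomially many relevant crossings, together with the moment bound of Section 3.2. Outside a negligible event, $\hat\eta$ is good at all the times under consideration.

Fix also a rightward crossing of $a-\frac12$. Restrict the law of $\hat\eta$ at that time to the height condition. By the same theorem, after removal of a negligible event, this law has density at most $\exp(CB^2n^{0.02})$ with respect to $\gamma$.

Start the walk with this density. Kill it when it leaves $[a,b]$ or when its configuration ceases to be good. By a union bound, it suffices to show that it reaches $b+1$ within $n^{1.1}$ steps with negligible probability.

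*Second step.* Define $f_z^\pm$ as in Section 5.2, with reference $\gamma$, but give the $j$th step the weight $e^{-\lambda j}$. These functions vanish on bad configurations. Each of the two outgoing values in (5.3) is now either $e^{-\lambda}\bar f$ or $0$, where $\bar f$ is the average appearing there.

With norms in $L^2(\gamma)$, set
$$\mathcal J(z)=\|f_z^+\|^2-\|f_z^-\|^2,\qquad D_x=\mathcal J(x-\tfrac12)-\mathcal J(x+\tfrac12).$$
Then $D_x$ is the $\gamma$-weighted sum, over configurations and both directions, of
$$(f_{\rm in}-\bar f)^2+\bar f^2-f_{\rm out}^2.$$
Here $\bar f^2-f_{\rm out}^2$ dominates both $(\bar f-f_{\rm out})^2$ and $\lambda\bar f^2$. In particular, $\mathcal J$ is nonincreasing. It is nonnegative because $f^-_{b+1/2}=0$.

Let $D=\mathcal J(z)-\mathcal J(z+m)$. For the sites $x\in(z,z+m)$, we obtain
$$\|f^\pm_{x-1/2}-f_z^\pm\|^2\le2mD,\qquad\lambda\|f^+_{x-1/2}\|^2\le2D_x.$$
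Averaging over $x$ and using $\lambda m^2\le1$ gives $\|f_z^+\|^2\le8D/(\lambda m)$.

Next compare the incoming value $f^+_{x-1/2}(\omega)$ with the outgoing value $f^-_{x-1/2}(\omega-2\mathbf 1_x)$. Since $\rho_x\le e^{CB}$ on good configurations, we get
$$\|\sqrt{\rho_x}\,f_z^+\|\le\|f_z^-\|+e^{CB}\sqrt{mD}.$$
Square this inequality and average over $x$. By the definition of a good configuration,
$$\mathcal J(z)\le m^{-1/3}\|f_z^+\|^2+e^{CB}\big(\|f_z^+\|\sqrt{mD}+mD\big)\le n^{o(1)}\lambda^{-1/2}D.$$
Thus $\mathcal J$ loses a fraction $n^{-o(1)}\lambda^{1/2}$ of its value every $m$ sites. Since $n\lambda^{7/8}=n^{0.0375}$,
$$\|f^+_{b+1/2}\|^2\le\exp\big(CB^2n^{0.02}-n^{0.0375-o(1)}\big).$$
The probability we seek is at most $e\,\|f^+_{b+1/2}\|$, which is negligible. $\square$

## 7. Proof of Theorem 2.4

Let $\mathcal P=\mathbb Q\times\mathbb Q_{>0}$. For $p=(x_p,h_p)\in\mathcal P$, let $\tau_n(p)$ be the time of the $\lceil\sigma h_p\sqrt n\rceil$th crossing of $\lfloor x_pn\rfloor+\frac12$. Set
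$$\Lambda_p^n(y)=\frac{L_{\tau_n(p)}(\lfloor yn\rfloor+\frac12)}{\sigma\sqrt n}.$$
We add the point $o=(0,0)$, with $\tau_n(o)=0$. The *left* and *right halves* of a curve are read starting from $x_p$. The *line* $y$ is the set of points with $x_p=y$.

### 7.1. Limits of single curves

The errors in Theorem 2.3 are negligible. We may therefore apply it from all starting sites at once, and hence from any stopping site in the exploration of a half curve.

Whenever a half curve rises to a level $\varepsilon$, it continues as an independent rescaled $\gamma$-walk until it returns to $o(1)$. In between, it stays below $\varepsilon$. Its jumps, including the one at the origin, vanish by Proposition 4.1. The curves are therefore tight, with continuous limits. For each limiting half $Y$, the process $\phi(Y)-\frac12\int\phi''(Y)$ is a martingale whenever $\phi\in C_b^2$ is constant near $0$. The same holds for the profile at the first crossing of an edge.

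Between its starting point and the origin, $Y$ spends no time at zero. This follows from Proposition 6.1, since the profile dominates the one at the first crossing of the same edge. The martingale property then extends to all $\phi\in C_b^2$ with $\phi'(0)=0$, so $Y$ is a reflected Brownian motion there.

Now let $0\le x_p<v$. The edge $\lfloor vn\rfloor+\frac12$ is crossed before $\tau_n(p)$ exactly when, at its first crossing, the height at $\lfloor x_pn\rfloor+\frac12$ is less than $\lceil\sigma h_p\sqrt n\rceil$. By the previous paragraph, the probability of this event tends to
$$\mathbb P(|\beta_{v-x_p}|<h_p)=\mathbb P(h_p+\beta>0\text{ on }[0,v-x_p]),$$
where $\beta$ is a standard Brownian motion. The right-hand side is the probability that the limiting curve stays positive up to $v$. Hence we have *exact absorption*: with probability tending to one, the walk has not gone macroscopically beyond the first zero of a half that starts away from the origin. The same holds on the negative side.

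Pass to a subsequence along which the following converge jointly:

- the curves $\Lambda_p^n$;
- the order of the times $\tau_n(p)$;
- the indicators that $\lfloor vn\rfloor+\frac12$ is crossed between $\tau_n(q)$ and $\tau_n(p)$, for rational $v$.

By Skorokhod's representation, we may assume that the convergence is almost sure. Write $\Lambda_p$ and $\prec$ for the limits. If $q\prec p$, then $\Lambda_q\le\Lambda_p$. For rational $y$,
$$\Lambda_p(y)=\sup\{h:(y,h)\prec p\},\qquad\sup\emptyset=0.\tag{7.1}$$
Let $\mathcal F_q$ be generated by the points $p\preceq q$, their order and their curves.

By Proposition 4.1, $\sup|\eta_{\tau_n(q)}|\le(\log N)^{5/9}$ outside a negligible event. We may thus restart the walk at $\tau_n(q)$, and apply Theorem 2.3 on the intervals that avoid the origin and the restarting site. In the limit, we obtain the following property and its mirror image.

> **(B)** On $\{q\prec p\}$, the left half of $\Lambda_p$ follows a Brownian motion until it meets $\Lambda_q$. This Brownian motion is independent of $\mathcal F_q$, the right half of $\Lambda_p$, and the ordered set $\{p'\prec p:x_{p'}>x_p\}$, taken together.

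### 7.2. Coalescence

**Lemma 7.1.** *Each half curve is a Brownian motion, reflected at zero on its way to the origin and exactly absorbed afterward. For each rational $y$, the following statements and their mirror images hold.*

1. *The left and right halves of the curves from the line $y$ form two independent families. Each family is obtained, in increasing order of height, from independent Brownian motions by coalescence.*
2. *If $x_q<y<y'$ and $\Lambda_q(y)>0$, there are almost surely rationals $h^-<\Lambda_q(y)<h^+$, arbitrarily close to each other, such that the right halves from $(y,h^\pm)$ merge before $y'$ and before reaching zero.*
3. *Two right halves that meet beyond their starting points coalesce.*

*Proof.* Suppose first that the individual laws are known for the curves from the line $y$. This is the case for $y=0$.

Take $q\prec p$ on this line. Follow a half of $\Lambda_p$ until it meets $\Lambda_q$, and then follow $\Lambda_q$. By (B), the resulting curve has the same law as that half of $\Lambda_p$. It also lies below it, so the two are equal. For the lowest of finitely many points, one half is absorbed at its first zero, so (B) makes its two halves independent. Induction with (B) gives (1).

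By (7.1), if $x_q<y$, then $\Lambda_q(y)$ is almost surely determined by the left family. It is therefore independent of the right family. Choose the two neighbors of $\Lambda_q(y)$ in a grid whose mesh tends to zero. This gives (2).

By (2) and monotonicity, $\Lambda_q$ coincides beyond $y'$ with a curve from the line $y$. Taking $y=0$ shows that the halves passing through the origin are exactly absorbed afterward. All the individual laws are now known, so (1) and (2) hold for every $y$. They imply (3), together with absorption. $\square$

### 7.3. The joint law

**Lemma 7.2.** *The family $(\Lambda_p)_{p\in\mathcal P}$ has the law of $(\mathfrak L(T(p),\cdot))_{p\in\mathcal P}$.*

*Proof.* Fix rationals $y_1<\dots<y_m$. Let $F_j$ be a bounded function of the order of finitely many points on the lines $y_j$ and $y_{j+1}$.

If $x_q\le y_j$, then (B) and Lemma 7.1 describe $\mathbb E[F_j\mid\mathcal F_q]$. It is computed from the order of the points preceding $q$, by running coalescing Brownian motions above $\Lambda_q|_{[y_j,y_{j+1}]}$ from the remaining points of the line $y_j$. The mirror description holds if $x_q\ge y_{j+1}$.

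We prove by induction on $m$ that, for $q$ on one of the lines,
$$\mathbb E\Big[\prod_jF_j\,\Big|\,\mathcal F_q\Big]=\prod_j\mathbb E[F_j\mid\mathcal F_q].\tag{7.2}$$
Write $F'=\prod_{j\ge2}F_j$.

*First step.* Suppose that $x_q=y_2$. Let $q=p_0\prec p_1\prec\dots\prec p_l$ include all the points of this line, above $q$, that occur in $F_1$ or $F_2$. Set
$$M_i=\mathbb E[F_1\mid\mathcal F_{p_i}],\qquad M_i'=\mathbb E[F'\mid\mathcal F_{p_i}].$$
Given $\mathcal F_{p_{i-1}}$, the variable $M_i$ is a function of the left half of $\Lambda_{p_i}$. By the induction hypothesis, $M_i'$ is a function of the right half and of the ordered set $\{p'\prec p_i:x_{p'}>y_2\}$. By (B) and coalescence, $M_i$ and $M'_i$ are conditionally independent. Thus $M_iM_i'$ is a martingale. As $M_l=F_1$, (7.2) follows.

*Second step.* If $x_q\ne y_2$, let $q_\varepsilon$ be the lowest point of $\{y_2\}\times\varepsilon\mathbb N$ above $\Lambda_q(y_2)$, with $\varepsilon$ rational. It is $\mathcal F_q$-measurable and follows $q$, so (7.2) holds at $q_\varepsilon$.

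Consider the side of the line $y_2$ that does not contain $q$. By Lemma 7.1, on this side, $\Lambda_{q_\varepsilon}$ approaches $\Lambda_q$ uniformly as $\varepsilon\to0$, and merges with it at a distance tending to zero. For each strip on this side, the description above therefore gives
$$\mathbb E[F_j\mid\mathcal F_{q_\varepsilon}]\to\mathbb E[F_j\mid\mathcal F_q].$$
Hence one of the two factors $\mathbb E[F_1\mid\mathcal F_{q_\varepsilon}]$ and $\mathbb E[F'\mid\mathcal F_{q_\varepsilon}]$ has an $\mathcal F_q$-measurable limit. Conditioning on $\mathcal F_q$ proves (7.2).

*Conclusion.* Include $0$ among the lines and take $q=o$. The orders associated with the different strips are independent. By Lemma 7.1, each has the same law as for the true self-repelling motion, for which the independence is a property of coalescing Brownian motions.

By Lemma 7.1(2) and absorption, any two ordered points on opposite sides of a line are separated in the order by a point of that line. The orders of the strips thus determine the whole order. By (7.1), they determine the curves. $\square$

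We may now realize $\mathfrak X$ on the same space, with $\Lambda_p=\mathfrak L(T(p),\cdot)$. Integrating the profiles and using exact absorption, we get
$$\frac{\tau_n(p)}{\sigma n^{3/2}}\longrightarrow T(p).\tag{7.3}$$

### 7.4. Exact merging

It remains to rule out journeys that leave no trace in the limiting profiles.

**Lemma 7.3.** *Let $q\prec p$, and let $u,v$ be rationals with $\max(x_p,x_q)<u<v$. Almost surely, if $\Lambda_p=\Lambda_q$ on $[u,v]$, then for large $n$ the walk does not cross $\lfloor vn\rfloor+\frac12$ between $\tau_n(q)$ and $\tau_n(p)$.*

*Proof.* If the curves vanish at a rational point of $(u,v)$, this is exact absorption. Otherwise, enclose both curves by means of Lemma 7.1(2). After renaming, it suffices to treat points $q\prec p$ on a common line $y$, with $y<u<v$ and $0\notin[y,v]$. We may restrict to the event that their right halves meet before $u$ and stay in $(\varepsilon,1/\varepsilon)$ on $[y,v]$.

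Let $\ell\le\ell'$ be the two unscaled profiles on $[yn,vn]$. Apply Theorem 2.3 to the walk restarted at $\tau_n(q)$. There is a $\gamma$-walk $S$, independent of $\ell$, such that $|\ell'-S|\le n^{0.03}$ up to the first edge $z_*$ at which $S-\ell\le n^{0.04}$. Here and below, we discard negligible events. Let $\tilde\ell$ equal $S$ before $z_*$ and $\ell$ from $z_*$ on. Then $\tilde\ell\le\ell'+n^{0.03}$.

Given $S$, the edge $z_*$ is a stopping site for $\ell$. Apply Theorem 2.3 there, and use Lemma 3.1(2) to join the two $\gamma$-walks. This shows that, as long as it exceeds $\varepsilon\sqrt n/4$, the curve $\tilde\ell$ is within $n^{0.05}$ of a $\gamma$-walk started from $\sigma h_p\sqrt n$. The same is true of $\ell'$, by Theorem 2.3 applied from time $0$.

Let $\chi$ be nondecreasing and Lipschitz, equal to $0$ below $\sigma\varepsilon/2$ and to $1$ above $\sigma\varepsilon$. (If $\sigma<1$, replace the threshold $\varepsilon\sqrt n/4$ above by $\sigma\varepsilon\sqrt n/4$.) For a profile $g$, set
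$$F(g)=\chi\Big(\frac{\min g}{\sqrt n}\Big)\min\Big\{\frac{\text{average of }g\text{ on }[un,vn]}{\sqrt n},\ \frac\sigma\varepsilon\Big\}.$$
This functional is nondecreasing, with Lipschitz constant $O(n^{-1/2})$ for the supremum norm. Consequently,
$$\mathbb E[F(\ell')-F(\tilde\ell)]=O(n^{-0.45}),\qquad F(\ell')-F(\tilde\ell)\ge-Cn^{-0.45}.$$

Independent Brownian motions cross at their first meeting. On the event under consideration, we therefore have $z_*<un$ with probability tending to one. In that case, $F(\ell')-F(\tilde\ell)$ is the average of $(\ell'-\ell)/\sqrt n$ on $[un,vn]$.

By Markov's inequality, with probability tending to one, the walk makes at most $n^{1.1}$ steps in $[un,vn]$ between $\tau_n(q)$ and $\tau_n(p)$. By Proposition 6.2, it does not cross this interval. $\square$

### 7.5. Conclusion

For $s<t$, the set $\{(x,h):\mathfrak L(s,x)<h<\mathfrak L(t,x)\}$ is open and has area $t-s$. The times $T(p)$, $p\in\mathcal P$, are therefore dense. By continuity, $\mathfrak X(T(p))=x_p$.

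Fix $t_0,\varepsilon>0$. Choose $o=p_0\prec p_1\prec\dots\prec p_m$, with $T(p_m)>t_0$, such that $\mathfrak X$ stays within $\varepsilon$ of $x_{p_i}$ on $[T(p_i),T(p_{i+1})]$. The curves $\Lambda_{p_i}$ and $\Lambda_{p_{i+1}}$ then agree outside $[x_{p_i}-\varepsilon,x_{p_i}+\varepsilon]$.

By Lemma 7.3 and its mirror image, for large $n$, the walk divided by $n$ stays within $2\varepsilon$ of $x_{p_i}$ between $\tau_n(p_i)$ and $\tau_n(p_{i+1})$. Together with (7.3), this gives
$$n^{-1}X_{\lfloor\sigma n^{3/2}t\rfloor}\longrightarrow\mathfrak X(t)\qquad\text{uniformly on }[0,t_0].$$
The limit law does not depend on the subsequence. The confined and original walks agree for their first $n^2$ steps, so the convergence holds for the walk (1.1). A change of scale gives the stated form.

Finally, fix a site and an integer $k$. With probability tending to one, $\tau_n((0,1))<n^2$ and the site has been visited at least $k$ times by then, since $\Lambda_{(0,1)}(0)=1$. Hence every site is almost surely visited infinitely often. $\square$
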